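\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\m}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title[The Poisson Lorentz gas]{Transience and Positive Diffusivity for the Poisson Lorentz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider a point particle reflecting elastically off unit balls whose centers form a Poisson process of intensity $\rho$ in $\R^d$, $d\geq3$. We prove that if $\rho$ is small and fixed, then with probability close to one the particle escapes to infinity, and it spreads at least diffusively as time tends to infinity. In particular, the Green--Kubo diffusivity is at least $c/\rho$, which is the order predicted by the linear Boltzmann equation.
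\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main Result}
Let $\omega$ be a Poisson process of intensity $\rho$ in $\R^d$, and place a closed unit ball at each of its points. The balls may overlap. Condition on the origin being uncovered, and release a particle there with a uniformly distributed unit velocity. The particle moves freely between elastic reflections. We denote its position and velocity by $X_t$ and $V_t$. This is the \emph{Poisson Lorentz gas}.

For small $\rho$ the mean free path is of order $1/\rho$, and kinetic theory predicts that $|X_t|$ is of order $\sqrt{t/\rho}$. This has been confirmed on time scales that diverge as $\rho\to0$. Our main result keeps $\rho$ fixed and sends $t\to\infty$. It shows that the particle is transient, and that the predicted rate holds as a lower bound.

\begin{theorem}\label{t:main}
For every $d\geq3$ and $\eta>0$ there exist $\rho_0,\theta>0$ such that for all $\rho\in(0,\rho_0)$ we have
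\begin{equation}\label{e:transient}
\P\Big(\lim_{t\to\infty}|X_t|=\infty\Big)\geq1-\eta
\end{equation}
and
\begin{equation}\label{e:spread}
\limsup_{t\to\infty}\frac1t\int_0^t\P\big(|X_s|\leq\theta\sqrt{t/\rho}\,\big)\,ds\leq\eta .
\end{equation}
\end{theorem}

One cannot take $\eta=0$, because the origin lies in a closed cavity with positive probability. An immediate consequence is that the Green--Kubo diffusivity does not vanish.

\begin{corollary}\label{c:gk}
For $d\geq3$ there exists $c>0$ such that for all sufficiently small $\rho$,
\[
\liminf_{\lambda\to0^+}\int_0^\infty e^{-\lambda t}\,\E[V_0\cdot V_t]\,dt\geq\frac c\rho .
\]
\end{corollary}
\begin{proof}
The velocity is stationary, so the integral equals $\frac12\lambda^2\int_0^\infty e^{-\lambda t}\E|X_t|^2dt$. Restrict this to $t\leq1/\lambda$ and use \eqref{e:spread} with $\eta=1/4$.
\end{proof}

These results exclude localization and subdiffusion. We do not prove a matching upper bound, and we do not prove a central limit theorem.

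\subsection{Motivation and Literature review}
For periodic scatterers in the plane with finite horizon, diffusion was proved by Bunimovich and Sinai~\cite{BS}. For Poisson scatterers, Gallavotti~\cite{Gal}, Spohn~\cite{Spo}, and Boldrighini, Bunimovich and Sinai~\cite{BBS} showed that as $\rho\to0$ the rescaled trajectory converges to a random flight process. Lutsko and T\'oth~\cite{LT} went further in $d=3$, and obtained Brownian motion over $o(|\rho\ln\rho|^{-2})$ mean free times. Polynomially long times have also been reached for the related lattice mirror model in high dimensions~\cite{EGH}. These results control the particle up to a time that depends on the density, and do not prevent it from being trapped afterwards.

Much less is known at fixed density; see~\cite{AL} and the recent survey~\cite{DL}. Ergodic properties of aperiodic planar gases with finite horizon are studied in~\cite{Len,CL}. To the best of our knowledge, neither transience nor a diffusive lower bound was known for Poisson scatterers in $d\geq3$.

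There are two main obstructions. First, a diffusing particle in $\R^3$ meets old scatterers again and again, so arguments based on fresh randomness eventually break down. Second, the usual alternative is to exploit hyperbolicity through a growth lemma. In $d\geq3$ the standard growth lemma requires a hypothesis on the complexity of singularities, even for disjoint periodic scatterers~\cite{BT}. Here we also have corners, cavities and unbounded free flights.

Our strategy comes from the work of Iyer and Nolen~\cite{IN} on noisy Bernoulli maps. They observe the process at suitable stopping times, and minorize its transition density by one that is constant on unit cubes. The formula of Kipnis and Varadhan~\cite{KV} then bounds the variance from below. No estimate on the corrector is needed, since it is periodic and cancels between lattice translates. The advantage of this argument for us is that it needs only a \emph{minorant}. We may ignore what the particle does in the complicated parts of the environment, and so we need no growth lemma.

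Since our system has no noise, we must first find a Markov chain inside it. We do this by marking collisions at which the past and the future are exactly independent. We then minorize the transitions using trajectories that bounce between well separated scatterers. These trajectories lose only a constant factor of measure per collision, while the trajectories we have to discard lose a power of $\rho$ per collision. This gap is what replaces the growth lemma. It gives no tail bound on the time between marks, which is why we obtain no upper bound.

Several other ingredients are adapted from earlier work. The monotone quantity in Lemma~\ref{l:stable} is a finite difference version of the quadratic form in~\cite{SC,Woj}, and convexity of the length functional is exploited in~\cite{BFK}. Product sets in billiards go back to~\cite{BS,You}. Producing exact regenerations with auxiliary labels is an idea from chains with infinite memory~\cite{Lal,CFF}. The detours in Lemma~\ref{l:network} are in the spirit of~\cite{AP}, and the comparison of a non-reversible chain with its symmetric part is standard (see~\cite{GL}).

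\subsection*{Plan of this paper}
Section~\ref{s:setup} introduces the collision map and a network of well separated scatterers. In Section~\ref{s:proof} we state a general lower bound for minorized Markov chains and three lemmas about the billiard, and deduce Theorem~\ref{t:main}. The general bound is proved in Section~\ref{s:general}. Section~\ref{s:regen} constructs the Markov chain, and Section~\ref{s:minor} verifies the minorization condition.

\section{The collision map and the network}\label{s:setup}
Let $\delta\in(0,1)$ be a small constant, to be chosen in terms of $d$ and $\eta$, and set
\[
\ell=\delta/\rho,\qquad \Lambda=\ell^{1/4},\qquad k_0=200 .
\]
The constants $C,c>0$ depend only on $d$ and $\delta$, and $C_0$ depends only on $d$. We always assume $\rho$ is small in terms of $d$ and $\delta$, and $o(\cdot)$ refers to $\rho\to0$.

\subsection{Collisions, words and blocks}
A \emph{collision} is a pair $(q,v)$, where $q$ lies on one of the spheres and outside the other balls, and $v$ is an outgoing unit vector. We write $\nu$ for the outward normal at $q$, $\cos\varphi=v\cdot\nu$, and $\tau$ for the length of the next flight. For almost every $\omega$ the collision map is defined almost everywhere, is invertible, and preserves $d\mu=\cos\varphi\,dq\,dv$. The Liouville measure of the flow is $\mu\times dt$ (see~\cite[Ch.~6]{CFS}).

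We identify configurations that differ by a translation in $\ell\Z^d$. The collision map then preserves the finite measure
\[
\m(A)=\ell^{-d}\,\E\,\mu\big(A\cap\{q\in[0,\ell)^d\}\big),
\]
whose mass lies between $c\rho$ and $C\rho$. By Poincar\'e recurrence, collision times almost surely do not accumulate.

From now on $X_0$ is uniform in $[0,\ell)^d$, conditioned on being uncovered. This does not change the law of $X_t-X_0$, and makes the flow stationary. The last collision before time $0$ has law proportional to $\tau\,d\m$. Under normalized $\m$, the variable $\rho\tau$ is exponential with a parameter depending only on $d$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{e:transfer}
\P(\text{the $n$-th collision lies in }A)\leq C\sqrt{\m(A)/\rho}.
\end{equation}

A \emph{word} is a sequence $(y_n)$ of centers with $y_n\neq y_{n+1}$. The word of a trajectory lists the balls it hits. A letter $y_n$ is \emph{sharp} if $|y_{n\pm1}-y_n|\geq\ell/2$ and the angle between $y_{n-1}-y_n$ and $y_{n+1}-y_n$ is at most $2\pi/3$. Almost every trajectory with one sharp letter has infinitely many in both directions. We denote their indices by $\dots<n_0<n_1<\cdots$, and call the piece from collision $n_j$ to collision $n_{j+1}$ the $j$-th \emph{block}.

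\subsection{The network}
Two centers \emph{see each other} if their distance lies in $[\ell/2,2\ell]$ and no other center is within distance $3$ of the segment joining them. A finite word is \emph{clean} if consecutive letters see each other and all interior letters are sharp.

For $z\in\Z^d$, let $\cA_z$ be the set of centers within distance $\ell/100$ of $\ell z$. Let $N=\E|\cA_z|$, which is a constant multiple of $\delta\ell^{d-1}$. Let $\cA_z^*$ consist of those $y\in\cA_z$ that see all but at most $N/100$ elements of $\cA_{z'}$, for each neighbor $z'$ of $z$. The site $z$ is \emph{good} if $0.9N\leq|\cA^*_z|\leq1.1N$. It is \emph{open} if it and all its neighbors are good. The definitions give the following fact.
\begin{equation}\label{e:common}
\parbox{0.82\linewidth}{If $z'$ is good and adjacent to both $z$ and $z''$ (possibly $z=z''$), then any $y\in\cA_z^*$ and $y''\in\cA^*_{z''}$ both see at least $N/2$ common elements of $\cA^*_{z'}$.}
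\end{equation}

\begin{lemma}\label{l:network}
If $\delta$ is small in terms of $d$, then $\E|\cA_0\setminus\cA_0^*|=o(N)$. Moreover, there exist the following objects, all covariant under lattice translations.
\begin{enumerate}
\item A connected set $\cC$ of open sites with $\P(0\in\cC)=1-o(1)$.
\item A finite-to-one map $\phi\colon\Z^d\to\cC$ that fixes every site of $\cC$.
\item For each lattice edge $\xi\xi'$, a simple path $\gamma_{\xi\xi'}$ in $\cC$ from $\phi(\xi)$ to $\phi(\xi')$.
\end{enumerate}
The number $n(e)$ of these paths that contain a given edge $e$ satisfies $\E\,n(e)^4\leq C$.
\end{lemma}
\begin{proof}
Add a center $y$ within distance $\ell/100$ of the origin, and let $Z$ count the elements of a neighboring $\cA_{z'}$ that it does not see. By the Mecke formula, $\E Z\leq C_0\delta N$. Consider two targets whose directions from $y$ differ by at least $\ell^{-1/2}$, which is the case for all but a fraction $o(1)$ of pairs. Their tubes of radius $3$ overlap in volume $O(\ell^{1/2})=o(1/\rho)$, so the events that they are blocked have covariance $o(1)$. Thus $\operatorname{var}Z=o(N^2)$. If $C_0\delta\leq1/200$ this proves the first claim, and it follows that a site is open with probability $1-o(1)$.

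Openness has a bounded range of dependence. By Peierls' argument, the $*$-connected clusters of non-open sites have exponentially decaying size, and the origin lies in or is enclosed by one of them with probability $o(1)$. Fill in the holes of each such cluster, and let $\cC$ be the set of sites lying in no filled cluster. Filled clusters are nested or disjoint, so each $\xi\notin\cC$ lies in a maximal one, $\Gamma(\xi)$, whose diameter has an exponential tail. The exterior $*$-boundary of $\Gamma(\xi)$ lies in $\cC$. It is nearest neighbor connected, as is the exterior $*$-boundary of any finite $*$-connected set~\cite{Tim}.

Let $\phi(\xi)$ be the lexicographically first site of this boundary. If $\xi$ and $\xi'$ are adjacent and not both in $\cC$, then $\phi(\xi)$ and $\phi(\xi')$ lie on one such boundary, and we join them along it. The distance that $\gamma_{\xi\xi'}$ reaches from $\xi$ has an exponential tail. Hence $\|n(e)\|_4\leq\sum_{\xi\xi'}\P(e\in\gamma_{\xi\xi'})^{1/4}\leq C$.
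\end{proof}

For $z\in\cC$, let $\cW_z$ be the set of clean words with $2k_0+3$ letters that alternate between $\cA_z^*$ and $\cA^*_{z+e_1}$, starting in $\cA_z^*$. We call these words \emph{cores}, and write $z(w)=z$ for $w\in\cW_z$. By \eqref{e:common},
\begin{equation}\label{e:count}
(N/2)^{2k_0+3}\leq|\cW_z|\leq(2N)^{2k_0+3}.
\end{equation}

\section{Proof of the lower bound (Theorem~\ref{t:main})}\label{s:proof}

\subsection{A general bound for minorized chains}
Let $F\geq0$ be a translation covariant random function on pairs of cores. Assume that
\begin{equation}\label{e:balance}
\pi(w):=\sum_{w'}F(w,w')=\sum_{w'}F(w',w)\leq\frac{C}{|\cW_{z(w)}|}.
\end{equation}
Assume also that there is a stationary field $a>0$ with $\E\,a(0)^{-2}\leq C$ such that
\begin{equation}\label{e:doeblin}
F(w,w')\geq\frac{a(z)}{|\cW_z|\,|\cW_{z'}|}
\quad\text{for all adjacent }z,z'\in\cC,\ w\in\cW_z,\ w'\in\cW_{z'}.
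\end{equation}
This is our minorization condition. Let $Y$ be the Markov chain with transition probabilities $F(w,w')/\pi(w)$, and let $P_w$ be its law when started at $w$.

\begin{proposition}\label{p:general}
Under \eqref{e:balance} and \eqref{e:doeblin}, the chain $Y$ is transient for almost every $\omega$. Moreover, for $n\geq2$ and $r\geq1$,
\begin{equation}\label{e:chain}
\E\sum_{w\in\cW_0}\pi(w)\sum_{j=0}^nP_w\big(|z(Y_j)|\leq r\big)\leq Cr\sqrt n ,
\end{equation}
where $\cW_0$ is empty if $0\notin\cC$.
\end{proposition}

No assumption is made on the range or the moments of the jumps.

\subsection{Minorizing the billiard}
In Section~\ref{s:regen} we attach random labels to the blocks of each trajectory, in a way that preserves the invariance of $\mu$, $\m$ and $\P$. We keep the same names for the labelled measures. Using the labels we declare some sharp collisions to be \emph{cuts}. A \emph{regeneration at $w$} is a cut that is the middle letter of an occurrence of the core $w$. Let
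\[
F(w,w')=N^{-1}\mu(\text{collision $0$ is a regeneration at $w$, and the next one is at $w'$}).
\]

\begin{lemma}\label{l:markov}
For almost every $\omega$, the two sums in \eqref{e:balance} are equal, and $N\pi(w)$ is the measure of the set of regenerations at $w$. Under $\mu$ conditioned on this set, the cores at successive regenerations have law $P_w$.
\end{lemma}

\begin{lemma}\label{l:flux}
The function $F$ satisfies \eqref{e:balance} and \eqref{e:doeblin}.
\end{lemma}

\begin{lemma}\label{l:typical}
Given $\eta>0$, one can choose $\delta$ and $K<\infty$ so that for all small $\rho$, a regeneration occurs during $[0,K\ell]$ with $\P$-probability at least $1-\eta$.
\end{lemma}

\subsection{Proof of Theorem~\ref{t:main}}
Choose $\delta$ and $K$ as in Lemma~\ref{l:typical}.

To prove \eqref{e:transient}, fix $\omega$ and a bounded ball $B\subset\R^d$. The flights that meet $B$ have finite $\mu$-measure, and hence so do the sharp collisions whose block meets $B$. Consider the Hopf decomposition of the return map on labelled sharp collisions~\cite[\S1.1]{Aar}. Almost every trajectory that meets $B$ infinitely often lies in the conservative part. If such a trajectory regenerates at $w$, then almost surely it does so infinitely often. By Lemmas~\ref{l:markov} and~\ref{l:flux} and Proposition~\ref{p:general}, these trajectories form a null set. Thus almost every trajectory with a regeneration tends to infinity, and \eqref{e:transient} follows from Lemma~\ref{l:typical}.

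To prove \eqref{e:spread}, let $L=K\ell$, and let $A_s$ be the event that a regeneration occurs during $[s,s+L]$. By stationarity, $\P(A_s)\geq1-\eta$. Regenerations are at least $\ell/3$ apart in time, and a regeneration at $w$ takes place within distance $2\ell$ of $\ell z(w)$.

Suppose $A_0$ and $A_s$ occur, $s\leq t$, and $|X_s-X_0|\leq\theta\sqrt{t/\rho}$. Let $Y_0$ be the core at the first regeneration after time $0$, and $Y_j$ the core at the first one after time $s$. Then
\[
j\leq n:=\lceil3(t+L)/\ell\rceil,\qquad
|z(Y_j)-z(Y_0)|\leq r:=\big(\theta\sqrt{t/\rho}+2L+4\ell\big)/\ell .
\]
Each value of $j$ accounts for a set of times $s$ of length at most $L$. The Liouville measure is $\mu\times dt$, and a cell has volume $\ell^d$. Therefore \eqref{e:chain} gives
\[
\int_0^t\P\big(A_0\cap A_s\cap\{|X_s-X_0|\leq\theta\sqrt{t/\rho}\}\big)\,ds
\leq L\cdot\frac{CLN}{\ell^d}\cdot r\sqrt n\leq CK^2\ell\,r\sqrt n .
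\]
After dividing by $t$, the right side has limit at most $CK^2\theta$ as $t\to\infty$. So the left side of \eqref{e:spread} is at most $2\eta+CK^2\theta$. Since $C$ and $K$ do not depend on $\rho$, we conclude by taking $\theta$ small and renaming $\eta$. \qed

\section{Bounds for minorized chains (Proposition~\ref{p:general})}\label{s:general}
For a function $f$ on cores, let $\bar f(z)$ be its average over $\cW_z$. For an edge $e=zz'$ of $\cC$ with $z'=z+e_i$, put $a_e=a(z)$ and $\nabla_e\bar f=\bar f(z')-\bar f(z)$. By \eqref{e:doeblin} and Jensen's inequality,
\begin{equation}\label{e:jensen}
a_e|\nabla_e\bar f|^2\leq\sum_{w\in\cW_z,\,w'\in\cW_{z'}}F(w,w')|f(w)-f(w')|^2 .
\end{equation}
By Lemma~\ref{l:network} and Cauchy--Schwarz, $\E[n(e)^2/a_e]\leq C$.

\begin{proof}[Proof of \eqref{e:chain}]
Let $\lambda=1/n$, and let $G$ be an independent random variable with $P(G=j)=\lambda(1-\lambda)^j$ for $j\geq0$. For $|h|\leq1$ define
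\[
f(w)=E_w\,e^{ih\cdot z(Y_G)} .
\]
The stationary function $e^{-ih\cdot z(w)}f(w)$ plays the role of the corrector. As in~\cite{IN}, it will cancel between lattice translates.

Let $P$ denote the transition operator. We have $|f|\leq1$ and $f=\lambda e^{ih\cdot z}+(1-\lambda)Pf$, so $|f-Pf|\leq2\lambda$. By stationarity of $|f|$ and \eqref{e:balance},
\begin{equation}\label{e:energy}
\E\sum_{w\in\cW_0}\sum_{w'}F(w,w')|f(w)-f(w')|^2
=2\operatorname{Re}\E\sum_{w\in\cW_0}\pi(w)f(w)^*(f-Pf)(w)\leq C\lambda ,
\end{equation}
where $*$ denotes complex conjugation.

Put $g(\xi)=\bar f(\phi(\xi))$. Covariance gives $\E g(e_i)=e^{ih_i}\E g(0)$. Using stationarity to sum over paths, and then Cauchy--Schwarz, \eqref{e:jensen} and \eqref{e:energy}, we find
\[
|e^{ih_i}-1|\,|\E g(0)|\leq\E\sum_{e\in\gamma_{0e_i}}|\nabla_e\bar f|
\leq\sum_{e=0e_1,\dots,0e_d}\E\big[n(e)|\nabla_e\bar f|\big]\leq C\sqrt\lambda .
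\]
Hence $|\E g(0)|\leq C\sqrt\lambda/|h|$.

Now $\E g(0)$ is the characteristic function of $z(Y_G)$, averaged over $\omega$, when $Y_0$ is uniform in $\cW_{\phi(0)}$. By Esseen's concentration inequality, the probability that this variable has norm at most $r$ is bounded by
\[
Cr^d\int_{|h|\leq1/r}\frac{\sqrt\lambda}{|h|}\,dh\leq Cr\sqrt\lambda .
\]
If $0\in\cC$, then $\phi(0)=0$ and $\pi\leq C/|\cW_0|$ on $\cW_0$. Also $P(G=j)\geq c/n$ for $j\leq n$. These facts give \eqref{e:chain}.
\end{proof}

\begin{proof}[Proof of transience]
Since $d\geq3$, there is a deterministic unit flow $\vartheta$ on $\Z^d$ from $0$ to infinity with $\sum\vartheta_{\xi\xi'}^2<\infty$. Let $\Theta_e$ be the sum of $|\vartheta_{\xi\xi'}|$ over the edges $\xi\xi'$ with $e\in\gamma_{\xi\xi'}$. By Cauchy--Schwarz and stationarity,
\[
\E\sum_e\frac{\Theta_e^2}{a_e}\leq\sum_{\xi\xi'}\vartheta_{\xi\xi'}^2\,\E\sum_{e\in\gamma_{\xi\xi'}}\frac{n(e)}{a_e}<\infty .
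\]
For finitely supported real $f$ we have $|\bar f(\phi(0))|\leq\sum_e\Theta_e|\nabla_e\bar f|$. Thus almost surely there is $C_\omega<\infty$ such that for all such $f$,
\begin{equation}\label{e:capacity}
\bar f(\phi(0))^2\leq C_\omega\sum_{w,w'}F(w,w')(f(w)-f(w'))^2=2C_\omega\sum_w\pi f\,(f-Pf).
\end{equation}
The equality uses \eqref{e:balance}.

Let $f(w)$ be the probability of being in $\cW_{\phi(0)}$ at some time $j\geq0$ before leaving a large box. Then the left side of \eqref{e:capacity} equals $1$. The last sum equals $\sum_{w\in\cW_{\phi(0)}}\pi(w)p_w$, where $p_w$ is the probability of leaving the box before returning to $\cW_{\phi(0)}$. Letting the box grow shows that some state is transient. The chain is irreducible by \eqref{e:doeblin}, so all states are transient.
\end{proof}

\section{Constructing the regenerations (Lemma~\ref{l:markov})}\label{s:regen}

\subsection{Stability of trajectories}
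The \emph{badness} of a block is the least $\beta\geq3$ with the following properties. The block has at most $\beta$ flights, each with length in $[1/\beta,\beta]$. We have $\cos\varphi\geq1/\beta$ at each of its collisions. Each flight stays at distance at least $1/\beta$ from all balls other than the two it joins. We write $\beta_j$ for the badness of block $j$. When collision $0$ is sharp we take $n_0=0$, and events involving blocks are understood to require this.

\begin{lemma}\label{l:tail}
For all $b\geq3$ we have $\m(\beta_0>b)\leq C/b$.
\end{lemma}
\begin{proof}
Each flight lies in at most one block. So the number of flights in block $0$ has $\m$-integral at most $C\rho$, and it remains to consider a single flight under normalized $\m$.

By the Mecke formula, its length exceeds $b$ with probability $e^{-c\rho b}$, and is less than $1/b$ with probability at most $C/b$. At either end, $\cos\varphi<1/b$ with probability at most $C/b^2$. Given the flight, the other centers form a Poisson process outside its unit neighborhood. So another ball comes within distance $1/b$ with probability at most $C\rho\,\E(1+\tau)/b\leq C/b$. Multiplying by the mass of $\m$ and using $\rho e^{-c\rho b}\leq C/b$ finishes the proof.
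\end{proof}

A \emph{polygon} with word $(y_n)$ is a sequence of points $q_n=y_n+\nu_n$ and vectors $v_n$, with $|\nu_n|\leq1$ and $|v_n|\leq1$, such that
\[
q_{n+1}-q_n=\tau_nv_n,\qquad v_n-v_{n-1}=a_n\nu_n .
\]
Here $\tau_n,a_n\geq0$ satisfy $\tau_n(1-|v_n|)=a_n(1-|\nu_n|)=0$, and the second equation is imposed only at interior letters. These are the optimality conditions for minimizing $\sum|q_{n+1}-q_n|$ over $q_n$ in the closed balls, which is a convex problem. So a finite word has a polygon for any prescribed endpoints in its end balls. By compactness, so does every infinite word.

A billiard trajectory is a polygon with $a_n=2\cos\varphi_n$. We call a block of a polygon \emph{genuine} if it is a piece of a billiard trajectory with finite badness. At a sharp letter, every polygon has adjacent flights of length at least $\ell/3$. It also has $|v_n-v_{n-1}|\geq2/3$, so that $|\nu_n|=1$.

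The \emph{window} $W_{j,k}$ is the word from letter $n_{j-k}-1$ to letter $n_{j+k+1}+1$, with block $j$ distinguished. For two polygons with the same word, $\Delta$ denotes the difference of corresponding quantities.

\begin{lemma}\label{l:stable}
Suppose two polygons share the window $W_{j,k}$ with $k\geq3$, and block $j$ of the first is genuine with badness $\beta$. Then on this block
\begin{equation}\label{e:stable}
|\Delta q|+|\Delta v|\leq\sqrt\beta\,\Lambda^{-k}.
\end{equation}
The same holds if, on one side of block $j$, the polygons instead share their word up to a common endpoint. If the right side of \eqref{e:stable} is at most $1/(10\beta)$, then block $j$ of the second polygon is genuine with badness at most $2\beta$.
\end{lemma}
\begin{proof}
We use primes for the second polygon. The definition gives
\begin{align*}
(\Delta q_{n+1}-\Delta q_n)\cdot\Delta v_n&=(\tau_n+\tau_n')(1-v_n\cdot v_n')\geq\tfrac12\tau_n|\Delta v_n|^2,\\
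\Delta q_n\cdot(\Delta v_n-\Delta v_{n-1})&=(a_n+a_n')(1-\nu_n\cdot\nu_n')\geq\tfrac12a_n|\Delta q_n|^2 .
\end{align*}
Thus $\Delta q\cdot\Delta v$ is nondecreasing along both flights and collisions, and its absolute value is at most $4$. Let $H_i=\Delta q_{n_i}\cdot\Delta v_{n_i}$.

At a sharp letter, $\nu_n$ is the direction of $v_n-v_{n-1}$, and so $|\Delta q_n|\leq3(|\Delta v_n|+|\Delta v_{n-1}|)$. Both adjacent flights are long. The first inequality above therefore yields
\[
|H_i|\leq\frac C\ell(H_{i+1}-H_{i-1}).
\]
Hence $D_i=H_{j+1+i}-H_{j-i}$ satisfies $D_i\leq(C/\ell)D_{i+1}$ for $i<k$, and so $D_1\leq8(C/\ell)^{k-1}$. All the increments along block $j$ are at most $D_1$, and there $\tau_n,a_n\geq1/\beta$. This gives \eqref{e:stable}.

At a common left endpoint, $\Delta q\cdot\Delta v=0$. In that case $0\leq H_i\leq(C/\ell)H_{i+1}$, and we conclude in the same way. A common right endpoint is symmetric.

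Under the last hypothesis we have $\tau_n'>0$ and $v_n'\neq v_{n-1}'$ throughout the block. So $|v_n'|=|\nu_n'|=1$, and the reflection law holds. The flights avoid their end balls by convexity, and the other balls by \eqref{e:stable}.
\end{proof}

The same monotonicity shows that a finite trajectory is determined by its word and its endpoints. By Lemma~\ref{l:stable}, a trajectory with infinitely many sharp letters in both directions is determined by its word. We may therefore regard $\mu$, on such trajectories, as a measure on words.

\subsection{Distortion}
Recall (see~\cite{SC}) that a dispersing wave front along a trajectory is described by its curvature just after each collision. This is a symmetric matrix $B_n\geq0$ with $B_nv_n=0$, and it evolves by
\[
B_{n+1}=M_{n+1}+S_{n+1}B_n(I+\tau_nB_n)^{-1}S_{n+1}.
\]
Here $S=I-2\nu\nu^T$, and with $\nu^\perp=\nu-(\cos\varphi)v$,
\[
M=2\cos\varphi\,(I-vv^T)+\frac2{\cos\varphi}\,\nu^\perp(\nu^\perp)^T .
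\]
The area of the front is multiplied by $\det(I+\tau_nB_n)$ along flight $n$, and is unchanged by reflections. Let $J$ be the product of these factors over a block. For a point source, the first factor is $\tau^{d-1}$ and the first arriving curvature is $\tau^{-1}(I-vv^T)$. On a block of badness $\beta$ we have $\|B_n\|\leq C\beta$. At a sharp collision, $2/3\leq B_n\leq C$ on $v_n^\perp$.

\begin{lemma}\label{l:distortion}
Suppose two trajectories, each carrying a front, share $k+1$ consecutive blocks. Suppose that on these blocks both have badness at most $\beta$, and $|\Delta q|+|\Delta v|\leq\varepsilon$. Then on the last block
\[
|\Delta\ln J|\leq C\beta^5(\varepsilon+\Lambda^{-k}).
\]
If both fronts start as point sources at the beginning of the first block, which may be incomplete, then the term $\Lambda^{-k}$ can be omitted.
\end{lemma}
\begin{proof}
Rotating $v_n'$ to $v_n$ changes $B_n'$ by at most $C\beta\varepsilon$. We then use the identity
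\[
B(I+\tau B)^{-1}-B'(I+\tau B')^{-1}=(I+\tau B)^{-1}(B-B')(I+\tau B')^{-1}
\]
on $v_n^\perp$, and the Lipschitz dependence of the recursion on $\tau$, $\nu$ and $v$. This gives
\[
\|\Delta B_{n+1}\|\leq\lambda_n\|\Delta B_n\|+C\beta^2\varepsilon ,
\]
where $\lambda_n\leq1$ always, and $\lambda_n\leq C\ell^{-2}\leq\Lambda^{-1}$ when $n$ is sharp.

At the first sharp collision $\|\Delta B\|\leq C$. For point sources, $\|\Delta B\|\leq C\beta^2\varepsilon$ after the first flight. Since a block has at most $\beta$ flights, on the last block we get $\|\Delta B\|\leq C\Lambda^{-k}+C\beta^3\varepsilon$, without the first term for point sources. Finally, each flight contributes at most $C\beta(\|\Delta B\|+\varepsilon)$ to $|\Delta\ln J|$.
\end{proof}

Taking $\varepsilon=0$ in this proof shows that fronts started in the remote past converge. We write $J_j(x)$ for the expansion of the limiting front over block $j$ of the trajectory $x$.

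Now consider trajectories with a given finite word $y_a,\dots,y_b$, and use the endpoints as coordinates. The area of a front issuing from $q_a$ relates $dv_a$ to $\cos\varphi_b\,dq_b$. Hence
\begin{equation}\label{e:density}
d\mu=p\,dq_a\,dq_b,\qquad
p=\frac{\cos\varphi_a\cos\varphi_b}{\tau_a^{d-1}\prod_{a<n<b}\det(I+\tau_nB_n)},
\end{equation}
where $B_n$ is the curvature of this front.

\subsection{Labels and cuts}
A window is \emph{safe} if its distinguished block is genuine in every polygon with that word. For a safe window $W$ of positive measure, let $b(W)$ be the essential infimum of $1/J$ on the distinguished block, over trajectories with window $W$. For all other windows put $b(W)=0$. Along almost every trajectory, $b(W_{j,k})$ is nondecreasing in $k$ and at most $1/J_j$.

Given the trajectory, let the \emph{labels} $U_j$ be independent and uniform on $[0,1/J_j]$. Define
\[
R_j=\min\{k\geq k_0:U_j<b(W_{j,k})\}.
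\]
Put $k(j)=k_0+j$ for $j\geq0$, and $k(j)=k_0-j-1$ for $j<0$. We call the sharp collision $n_0$ a \emph{cut} if $R_j\leq k(j)$ for all $j\in\Z$.

\begin{lemma}\label{l:radius}
Let $k\geq k_0$. If $\beta_i\leq\Lambda^{k/30}$ for all $|i-j|\leq k$, then given the trajectory, $R_j>k$ with probability at most $\Lambda^{-k/4}$. Consequently,
\begin{equation}\label{e:radius}
\m(R_0>k)\leq C\Lambda^{-k/40},\qquad \m(\text{sharp, but not a cut})=o(\rho).
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta=\Lambda^{k/30}$, and take any polygon with window $W_{j,k}$. On the blocks with $|i-j|\leq k/2$, Lemma~\ref{l:stable} shows that it is within $\sqrt\beta\Lambda^{-\lfloor k/2\rfloor}$ of our trajectory, and is genuine with badness at most $2\beta$. In particular the window is safe. If the polygon is a trajectory, Lemma~\ref{l:distortion} gives
\[
|\Delta\ln J_j|\leq C\beta^{11/2}\Lambda^{-\lfloor k/2\rfloor}\leq\Lambda^{-k/4}.
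\]
So $b(W_{j,k})J_j\geq1-\Lambda^{-k/4}$, which proves the first claim.

The return map on sharp collisions preserves $\m$. Thus Lemma~\ref{l:tail} gives the first bound in \eqref{e:radius}. Summing it over $j$ with $k=k(j)$ gives $C\Lambda^{-k_0/40}=C\ell^{-5/4}=o(\rho)$.
\end{proof}

\subsection{Independence at a cut}
Fix $\omega$ and a core $w$, and consider trajectories that have $w$ centered at collision $0$. The \emph{past} consists of the letters up to the end of $w$, and the labels $U_j$ with $j<0$. The \emph{future} consists of the letters from the beginning of $w$ onward, and the labels $U_j$ with $j\geq0$. By the choice of $k(j)$, the window $W_{j,k(j)}$ is determined by the past if $j<0$, and by the future if $j\geq0$.

\begin{lemma}\label{l:splice}
For almost every $\omega$, under $\mu$ conditioned on a regeneration at $w$, the past and the future are independent.
\end{lemma}
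\begin{proof}
Write $b_j=b(W_{j,k(j)})$. Given the trajectory $x$, the probability of a cut is
\[
\sigma(x)=\prod_jb_j(x)J_j(x).
\]
Given also the cut, the labels are independent and uniform on $[0,b_j]$. It therefore suffices to show that the past and future words are independent under $\sigma\mu$. Equivalently, we must show that $\sigma\mu\otimes\sigma\mu$ is invariant under the map
\[
\Sigma(x^1,x^2)=(x^{12},x^{21}),
\]
where $x^{12}$ has the past word of $x^1$ and the future word of $x^2$, and $x^{21}$ is defined symmetrically.

Let $A$ be the set of pairs with $\sigma(x^1)\sigma(x^2)>0$. For such a pair, every window $W_{j,k(j)}$ of $x^{12}$ is a safe window of $x^1$ or $x^2$. So the polygon of $x^{12}$ is a trajectory, and the same holds for $x^{21}$. Define
\[
\cK=\prod_j\frac{J_j(x^1)J_j(x^2)}{J_j(x^{12})J_j(x^{21})};
\]
we show below that this converges. The factors $b_j$ are only exchanged by $\Sigma$, and so
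\begin{equation}\label{e:sigma}
\cK\,\sigma(x^{12})\sigma(x^{21})=\sigma(x^1)\sigma(x^2).
\end{equation}

\emph{Step 1: Finite splices.}
Let $x^{12}_n$ be the polygon with the word of $x^{12}$ on $[-n,n]$, the left endpoint $q_{-n}(x^1)$, and the right endpoint $q_n(x^2)$. Define $x_n^{21}$ similarly. We treat the incomplete pieces at the two ends as blocks.

By Lemma~\ref{l:tail} and Borel--Cantelli, for almost every pair there is $j_0\geq k_0$ with the following property. For $|j|\geq j_0$, all blocks of $x^1$ and $x^2$ with index at most $2|j|$ in absolute value have badness at most $\Lambda^{|j|/50}$.

Compare $x_n^{12}$ with $x^1$ on the blocks $j\leq-j_0$, and with $x^2$ on the blocks $j\geq j_0$. The common endpoint case of Lemma~\ref{l:stable} shows that these blocks are genuine. For large $n$ the remaining blocks are genuine too, since their safe windows lie inside $[-n,n]$. So $x_n^{12}$ and $x_n^{21}$ are trajectories for all large $n$.

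In the coordinates of \eqref{e:density}, the map $\Sigma_n(x^1,x^2)=(x_n^{12},x_n^{21})$ only permutes words and endpoints. On the set $A_n$ where both images are trajectories, it is therefore injective, and its Jacobian with respect to $\mu\otimes\mu$ is
\[
\cK_n=\frac{p(x_n^{12})\,p(x_n^{21})}{p(x^1)\,p(x^2)}.
\]
Here $p$ is the density \eqref{e:density} on $[-n,n]$.

\emph{Step 2: Convergence of the Jacobians.}
Write $\ln\cK_n$ as a sum over blocks, pairing the blocks of $x_n^{12}$ with those of $x^1$ for $j<0$ and with those of $x^2$ for $j\geq0$. Do the same for $x_n^{21}$. By Lemma~\ref{l:stable}, the factors $\cos\varphi$ at the endpoints contribute a term that tends to $0$ as $n\to\infty$.

For $j\geq j_0$, apply Lemmas~\ref{l:stable} and~\ref{l:distortion} to the blocks between $j/2$ and $j$. For $j\leq-j_0$, apply them to the blocks between $2j$ and $j$, using the point source case if $-n$ falls in this range. In both cases the $j$-th term is at most $C\Lambda^{-|j|/4}$, uniformly in $n$.

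For fixed $j$, the same two lemmas show that the $j$-th term converges as $n\to\infty$ to the $j$-th term of $\ln\cK$. By dominated convergence, the product $\cK$ converges and $\cK_n\to\cK$ almost everywhere on $A$.

\emph{Step 3: Conclusion.}
Let $\Psi\geq0$ be a bounded function of finitely many letters of the two words. For large $n$ we have $\Psi\circ\Sigma_n=\Psi\circ\Sigma$. By Fatou's lemma and Step 1,
\[
\int_A(\Psi\circ\Sigma)\,\cK\,d\mu\,d\mu\leq\liminf_{n\to\infty}\int_{A_n}(\Psi\circ\Sigma_n)\,\cK_n\,d\mu\,d\mu\leq\int\Psi\,d\mu\,d\mu .
\]
The cylinder of $w$ has finite measure, so this extends to all measurable $\Psi\geq0$. Multiply $\Psi$ by $\sigma\otimes\sigma$ and use \eqref{e:sigma}. We obtain $\Sigma_*(\sigma\mu\otimes\sigma\mu)\leq\sigma\mu\otimes\sigma\mu$. The two sides have the same finite mass, and hence are equal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:markov}]
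By Poincar\'e recurrence for $\m$, almost every trajectory with a regeneration has infinitely many in both directions. The map from one regeneration to the next preserves $\mu$. This shows that both sums in \eqref{e:balance} equal $N^{-1}$ times the measure of the set of regenerations at $w$.

Suppose collision $0$ is a regeneration, and let $i>0$. Then $n_i$ is a cut if and only if $R_j\leq k(j-i)$ for all $j$. For $j<0$ this holds automatically, because $R_j\leq k(j)\leq k(j-i)$. For $j\geq0$ the value of $R_j$ is determined by the future, because $R_j\leq k(j)$. So all later regenerations, and their cores, are determined by the future. In the same way, the earlier ones are determined by the past.

Shifting the $j$-th regeneration to collision $0$ and applying Lemma~\ref{l:splice} now gives the Markov property.
\end{proof}

\section{Minorizing the transitions (Lemmas~\ref{l:flux}, \ref{l:typical})}\label{s:minor}

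\subsection{The measure of a clean word}
Consider a clean word with $n$ flights. Every polygon with this word stays at distance at least $1$ from the other balls. At its interior letters it obeys the reflection law with $\cos\varphi\geq1/3$. It is therefore a trajectory, provided that its endpoints lie on the end spheres and its end flights point outward.

This last condition holds, with $\cos\varphi\geq1/3$, if each endpoint lies in the cap of angular radius $\pi/3$ facing the adjacent center. In \eqref{e:density}, each flight contributes a factor between $c\ell^{d-1}$ and $C\ell^{d-1}$ to the denominator. Hence
\begin{equation}\label{e:clean}
(c\ell^{1-d})^n\leq\mu(\text{trajectories with this word})\leq(C\ell^{1-d})^n .
\end{equation}
All blocks between interior letters have badness at most $3\ell\leq\Lambda^{k_0/30}$.

\begin{proof}[Proof of Lemma~\ref{l:flux}]
Since $N\ell^{1-d}$ is a constant, \eqref{e:count} and \eqref{e:clean} give
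\[
\pi(w)\leq N^{-1}(C\ell^{1-d})^{2k_0+2}\leq C/|\cW_{z(w)}| .
\]
Together with Lemma~\ref{l:markov} this proves \eqref{e:balance}.

For \eqref{e:doeblin}, let $z,z'\in\cC$ be adjacent, $w\in\cW_z$ and $w'\in\cW_{z'}$. As $d\geq3$, there is a coordinate vector $e$ orthogonal to both $e_1$ and $z'-z$. By \eqref{e:common}, there are at least $(N/2)^4$ words $u$, with letters in
\[
\cA^*_{z+e},\quad\cA^*_z,\quad\cA^*_{z'},\quad\cA^*_{z'+e}
\]
in this order, such that $wuw'$ is clean. (Consecutive lattice steps are orthogonal or opposite, so the interior letters are sharp.) This word has $n_*=4k_0+9$ flights. It contains no core other than $w$ and $w'$, because every other subword of the right length has a step in the direction $\pm e$.

Fix $u$, and place collision $0$ at the middle of $w$. Let $L\geq L_0$, where $L_0$ is a large constant depending only on $d$. Extend $wuw'$ by $L$ letters on the left, alternating between $\cA^*_{z+e_1}$ and $\cA^*_z$, and likewise by $L$ letters on the right. By \eqref{e:common} there are at least $(N/2)^{2L}$ clean extensions. By \eqref{e:clean}, the trajectories that follow one of them have total measure at least
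\begin{equation}\label{e:thick}
(N/2)^{2L}(c\ell^{1-d})^{n_*+2L}\geq\kappa^L\ell^{(1-d)n_*},
\end{equation}
where $\kappa\in(0,1)$ does not depend on $\rho$.

For such a trajectory, the middle letters of $w$ and $w'$ are both cuts if and only if $R_j\leq k'(j)$ for all $j$. Here $k'(j)=\min\{k(j),k(j-2k_0-7)\}$.

When $|j|\leq L/3$, the window $W_{j,k'(j)}$ lies inside the extended clean word. By Lemma~\ref{l:radius}, the conditions for these $j$ all hold with conditional probability at least $1-4\sum_{k\geq k_0}\Lambda^{-k/4}\geq1/2$.

When $|j|>L/3$, it is enough that $R_j\leq|j|/2$. Let $\epsilon_L(z)$ be the $\mu$-measure of all sharp collisions within distance $2\ell$ of $\ell z$ for which this fails for some $|j|>L/3$. By \eqref{e:radius},
\[
\E\,\epsilon_L(z)\leq C\ell^d\Lambda^{-L/300}=C\ell^{\,d-L/1200}.
\]
Let $L(z)$ be the least $L\geq L_0$ for which $\epsilon_L(z)\leq\frac14\kappa^L\ell^{(1-d)n_*}$. If $L_0$ is large and $\rho$ is small, Markov's inequality gives
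\[
\P(L(z)>L)\leq\ell^{-L/2400}\qquad\text{for all }L\geq L_0 .
\]
In particular, $\E\,\kappa^{-2L(z)}\leq C$.

Take $L=L(z)$ in \eqref{e:thick}. The labelled trajectories that follow $wuw'$ and regenerate at both cores then have measure at least $\frac14\kappa^{L(z)}\ell^{(1-d)n_*}$. Summing over $u$ and using \eqref{e:count}, we obtain
\[
F(w,w')\,|\cW_z|\,|\cW_{z'}|\geq c\,\kappa^{L(z)}N^{-1}N^{4k_0+10}\ell^{(1-d)n_*}\geq c\,\kappa^{L(z)} .
\]
This is \eqref{e:doeblin} with $a(z)=c\kappa^{L(z)}$.
\end{proof}

\subsection{Typical trajectories regenerate}
We use the Boltzmann--Grad limit~\cite{Gal,Spo} in the following form. For fixed $n$, the directions of the first $n$ flights, together with their lengths multiplied by $\rho$, converge in law as $\rho\to0$. In the limit the lengths are independent exponential variables, with a parameter depending only on $d$. The directions form an independent Markov chain with transition density proportional to $|v-v'|^{3-d}$, which is bounded below.

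\begin{proof}[Proof of Lemma~\ref{l:typical}]
A \emph{pattern} is a run of $2k_0+3$ consecutive letters that alternate between $\cA_z$ and $\cA_{z+e_1}$ for some $z$, starting in $\cA_z$. After rescaling by $\rho$, this is a condition on the collision points relative to the fixed lattice $\delta\Z^d$.

From any collision, the limiting process produces a pattern within a bounded number of flights, with probability bounded below. So it almost surely produces one. Thus for each $\delta$ there exist $n$ and $K$ such that for small $\rho$, with probability at least $1-\eta/4$, a pattern is completed within the first $n$ collisions and before time $K\ell$.

Condition on the trajectory up to the $n$-th collision, and consider the first pattern. The centers that have not been hit form a Poisson process outside the unit neighborhood of the path. So the probability that one of them lies within distance $3$ of a segment of the pattern is at most $C_0k_0\rho\ell=C_0k_0\delta$. We choose $\delta$ so that this is at most $\eta/4$, and so that Lemma~\ref{l:network} applies.

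In the limiting process, almost surely no collision point lies on a flight other than the two adjacent to it. So with probability $1-o(1)$, none of the centers that were hit obstructs the pattern either. Outside these events, the pattern is a clean word.

Finally, consider three kinds of exceptional collisions:
\begin{enumerate}
\item those with a center in some $\cA_z\setminus\cA_z^*$;
\item those within distance $2\ell$ of $\ell z$ for some $z\notin\cC$;
\item those that are sharp but are not cuts.
\end{enumerate}
Each kind has $\m$-measure $o(\rho)$. For the first this follows from Lemma~\ref{l:network}. For the second, Cauchy--Schwarz gives the bound $C\rho\,\P(0\notin\cC)^{1/2}$. For the third it is \eqref{e:radius}.

By \eqref{e:transfer}, with probability $1-o(1)$ none of the first $n$ collisions is exceptional. In that case the clean pattern is a core, and its middle letter is a regeneration.
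\end{proof}

\begin{thebibliography}{99}
\bibitem{Aar} J.~Aaronson. \emph{An introduction to infinite ergodic theory}. Amer. Math. Soc., 1997.
\bibitem{AL} R.~Aimino and C.~Liverani. Deterministic walks in random environment. \emph{Ann. Probab.} 48, 2020.
\bibitem{AP} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24, 1996.
\bibitem{BT} P.~B\'alint and I.~P. T\'oth. Exponential decay of correlations in multi-dimensional dispersing billiards. \emph{Ann. Henri Poincar\'e} 9, 2008.
\bibitem{BBS} C.~Boldrighini, L.~A. Bunimovich and Ya.~G. Sinai. On the Boltzmann equation for the Lorentz gas. \emph{J. Stat. Phys.} 32, 1983.
\bibitem{BS} L.~A. Bunimovich and Ya.~G. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. \emph{Comm. Math. Phys.} 78, 1981.
\bibitem{BFK} D.~Burago, S.~Ferleger and A.~Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \emph{Ann. of Math.} 147, 1998.
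\bibitem{CL} G.~Canestrari and M.~Lenci. K-mixing for aperiodic Lorentz gases. arXiv:2607.24498.
\bibitem{CFF} F.~Comets, R.~Fern\'andez and P.~A. Ferrari. Processes with long memory: regenerative construction and perfect simulation. \emph{Ann. Appl. Probab.} 12, 2002.
\bibitem{CFS} I.~P. Cornfeld, S.~V. Fomin and Ya.~G. Sinai. \emph{Ergodic theory}. Springer, 1982.
\bibitem{DL} M.~F. Demers and C.~Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.
\bibitem{EGH} D.~Elboim, A.~Gloria and F.~Hern\'andez. Diffusivity of the Lorentz mirror model in high dimensions. Preprint, 2025.
\bibitem{Gal} G.~Gallavotti. Divergences and the approach to equilibrium in the Lorentz and the wind-tree models. \emph{Phys. Rev.} 185, 1969.
\bibitem{GL} A.~Gaudilli\`ere and C.~Landim. A Dirichlet principle for non reversible Markov chains and some recurrence theorems. \emph{Probab. Theory Related Fields} 158, 2014.
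\bibitem{IN} G.~Iyer and J.~Nolen. Residual diffusivity for noisy Bernoulli maps. arXiv:2409.12410.
\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104, 1986.
\bibitem{Lal} S.~P. Lalley. Regenerative representation for one-dimensional Gibbs states. \emph{Ann. Probab.} 14, 1986.
\bibitem{Len} M.~Lenci. Aperiodic Lorentz gas: recurrence and ergodicity. \emph{Ergodic Theory Dynam. Systems} 23, 2003.
\bibitem{LT} C.~Lutsko and B.~T\'oth. Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit. \emph{Comm. Math. Phys.} 379, 2020.
\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys} 42, 1987.
\bibitem{Spo} H.~Spohn. The Lorentz process converges to a random flight process. \emph{Comm. Math. Phys.} 60, 1978.
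\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\bibitem{Woj} M.~P. Wojtkowski. Measure theoretic entropy of the system of hard spheres. \emph{Ergodic Theory Dynam. Systems} 8, 1988.
\bibitem{You} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} 147, 1998.
\end{thebibliography}
\end{document}
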